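# ON THE STRENGTH OF THE ZARISKI TOPOLOGY

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Let $X$ be a variety of dimension at least 2 over an algebraically closed field $K$, other than a surface over $\overline{\mathbb F}_p$. We show that the poset of irreducible closed subsets of $X$ is bi-interpretable with the weak monadic second order structure of $K$. For affine surfaces over $\overline{\mathbb F}_p$ the poset is decidable. As an application, under the first hypothesis the Zariski topology determines $X$ up to normalization and inseparability, also when $K$ is countable.

## Contents

1. Introduction
2. Hypersurfaces and their divisor classes
3. Defining transversality
4. Defining the fibres of a function
5. The field and its finite subsets
6. The decidable case
7. Homeomorphisms
8. Earlier work

## 1. INTRODUCTION

A variety here is an irreducible, separated variety over an algebraically closed field $K$, identified with its set of $K$-points. Two ordered sets are attached to a variety $X$:

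- the lattice $L(X)$ of Zariski closed subsets;
- the poset $P(X)$ of irreducible closed subsets, which is 0-definable in $L(X)$.

Tressl [Tressl2016] shows for a range of topological lattices that dimension at least 2 forces an interpretation of $(\mathbb N,+,\cdot)$. For the Zariski topology he proves this for $L(K^n)$ (loc. cit. 7.1). He asks whether $P(\mathbb C^2)$ also interprets arithmetic and whether it defines the affine subspaces.

We determine the exact strength of these structures. Let $W(K)$ be the weak monadic second order structure of the field $K$, i.e., the poset of finite subsets of $K$ with the field structure on its atoms. Call $X$ **exceptional** if $\dim X=2$ and $K$ is algebraic over a finite field. For every non-exceptional $X$ of dimension at least 2 we prove:

- *$P(X)$ and $L(X)$ are bi-interpretable with $W(K)$ after naming parameters, and they interpret $(\mathbb N,+,\cdot)$ without parameters* (5.3).
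- *Every homeomorphism from $X$ onto a variety is, after a field isomorphism, induced by an isomorphism between the perfections of the normalizations* (7.2).

The exception is necessary: $P(X)$ is decidable for every exceptional affine $X$ (6.1).

The first statement was known for $X=\mathbb P^2$ in characteristic 0, by Berarducci and Gallinaro [BerGal2025]. The second was known for quasi-projective varieties over uncountable fields, by Castle and O'Gorman [CasOGo2026]. Over countable algebraically closed fields, Kollár, Lieblich, Olsson and Sawin [KLOS2023] prove it for normal projective varieties of dimension at least 4 in characteristic 0. New cases include all surfaces and threefolds over $\overline{\mathbb Q}$ and all varieties of dimension at least 3 over $\overline{\mathbb F}_p$.

The main task is to say in $P(X)$ that a function $f$ is constant on a hypersurface $\Gamma$. If it is, and if $S_1,S_2$ meet transversally and only inside $\Gamma$, then $f|_{S_1}$ can be glued to a constant on $S_2$. The zero set of the glued function is visible in the poset. We show that for well chosen $S_1,S_2$ all other gluings are accounted for by a group whose rank is bounded independently of $\Gamma$. So it is enough to test a fixed number of translates $f-a$.

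Section 2 collects the geometric tools. The formula is built in sections 3 and 4 and applied in sections 5 and 7. Section 8 says which ideas come from earlier work. "Definable" allows parameters.

## 2. HYPERSURFACES AND THEIR DIVISOR CLASSES

A *curve* is an irreducible closed subset of dimension 1, and a *hypersurface* is one of codimension 1. We write $Z(g)$ for the zero set of $g$. "Almost all" means all but finitely many.

We use Bertini's theorems in the following form [Jouano1983, 6.3]. If a morphism from a variety $V$ to $\mathbb P^n$ has image of dimension $\geq2$, then the preimage of a general hyperplane is nonempty and irreducible. For an immersion of a smooth $V$, the scheme theoretic preimage of a general hyperplane is smooth.

**2.1. Lemma.** *Let $V$ be an affine variety of dimension $\geq 2$, let $w\in\mathcal O(V)$ and let $J\neq0$ be an ideal. Put $Q=Z(w)\cap Z(J)$. There is a finite dimensional space $\Lambda$ generating $J$ such that $Z(g)\setminus Q$ is nonempty and irreducible for general $g\in w+\Lambda$. If $Q$ contains no hypersurface, then $Z(g)$ is a hypersurface.*

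*Proof.* Let $\Lambda$ be spanned by generators of $J$ and $h,hx_1,\dots,hx_n$, where $0\ne h\in J$ and the $x_i$ generate $\mathcal O(V)$. Apply Bertini to the linear system $Kw+\Lambda$ on $V\setminus Q$. The last assertion holds because $Z(g)$ has pure codimension 1. □

In particular, given two disjoint finite sets, some hypersurface contains the first and misses the second.

**2.2. Reminder on Hilbert's irreducibility theorem.** Suppose $K$ is not algebraic over a finite field. Finitely many given varieties and functions are defined over a finite extension $k$ of the field generated by a transcendence basis of $K$. The field $k$ is Hilbertian [FriJar2008, chapters 12, 13], and $G=\operatorname{Aut}(K/k)$ has finite orbits on subvarieties.

Let $w+\Lambda$ be a finite dimensional affine space of sections of a line bundle. Let $T$ be a locally closed curve on which $\Lambda$ has no base point, all defined over $k$. Then:

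*For all $g$ in a Hilbert subset of $(w+\Lambda)(k)$, the set $Z(g)\cap T$ consists of at most one $G$-orbit.*

Indeed, $\{(t,g)\mid g(t)=0\}$ is an affine bundle over $T$, so it is irreducible of dimension $\dim\Lambda$. Over a dense open subset of $w+\Lambda$ it is empty, or a finite radicial cover of an irreducible finite étale cover. Hilbert's theorem applies to the latter. Finite intersections of Hilbert subsets are Zariski dense, so finitely many such conditions can be imposed on a general $g$.

We also use the theorem of the base: the Néron–Severi group $\operatorname{NS}$ of a smooth projective variety is finitely generated.

**2.3. Lemma.** *Let $Y_1,\dots,Y_m$ be irreducible closed subsets of a smooth projective variety $V$. Let $M$ be the group of elements of $\operatorname{Pic}^0(V)$ that become trivial on the normalization of every $Y_j$. There is a morphism $a$ from $V$ to an abelian variety $A$, constant on each $Y_j$, such that $a^*\operatorname{Pic}^0(A)$ is a subgroup of finite index in $M$.*

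*Proof.* $M$ is closed, so its reduced identity component $M^0$ is an abelian variety. Let $A$ be its dual. The Poincaré bundle gives $a:V\to A$ such that $a^*$ is the inclusion of $M^0$.

If $a$ were nonconstant on $Y_j$, there would be a smooth projective curve $T$, mapping to the normalization of $Y_j$, with $T\to A$ nonconstant. Then $\operatorname{Jac}(T)\to A$ is nonzero, whereas its dual $M^0\to\operatorname{Pic}^0(T)$ is zero. This is impossible. □

**2.4. Notation.** Until 5.2, $U$ is a smooth affine variety of dimension $d\geq2$. Fix a normal projective variety $\overline U\subseteq\mathbb P^n$ with $U=\overline U\cap\mathbb A^n$, and let $U^\circ$ be its smooth locus. The components of $\overline U\setminus U$ are hypersurfaces; let $b$ be their number.

**2.5. Lemma.** *There is a homomorphism $\nu$ from $\operatorname{Div}(U^\circ)$ to a finitely generated group with the following property. Let $C\subseteq U^\circ$ be the zero set in $\overline U$ of $d-1$ forms of positive degree. If $\nu(D)=0$ and $\mathcal O(D)$ is trivial on $C$, then a positive multiple of $D$ is principal.*

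*Proof.* By de Jong [deJong1996] there is a generically finite surjection $\alpha:V\to\overline U$ with $V$ smooth and projective. Let $D^\sharp$ be the closure in $V$ of the pullback of $D$ to $\alpha^{-1}(U^\circ)$. Let $\nu(D)$ be its class in $\operatorname{NS}(V)$.

Apply 2.3 to the components of $\alpha^{-1}(C)$. We claim that $a$ is constant. Otherwise choose $x\in V$ where $\alpha$ is quasi-finite and such that $a(x)$ is outside the nonempty finite set $a(\alpha^{-1}C)$. Take a hyperplane section of $A$ through $a(x)$ that misses this set. A component through $x$ of its preimage is mapped by $\alpha$ onto a hypersurface of $\overline U$ disjoint from $C$. But $d-1$ forms have a common zero on every projective variety of dimension $d-1$.

Hence $M$ is finite and a multiple of $D^\sharp$ is principal. Pushing forward by $\alpha$ gives the assertion. □

We write $\rho$ for the rank of the target of $\nu$.

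## 3. DEFINING TRANSVERSALITY

Points, curves and hypersurfaces are 0-definable in $P(U)$ by their height. Boolean relations between elements of $P(U)$ are expressed by quantifying over points. So the following are parameter free formulas in the language of posets.

**3.1. Definition.** $\operatorname{Sep}(Y_1,Y_2,H,Z)$ says that there is a hypersurface $D$ with
$$(D\cap Y_1)\setminus H=(Z\cap Y_1)\setminus H\quad\text{and}\quad(D\cap Y_2)\setminus H=\emptyset .$$
For a curve $Y$, a hypersurface $S$ and a point $p$, the formula $\operatorname{Tr}(Y,S,p)$ says that there are a hypersurface $H$ and a curve $C\not\ni p$ such that

(a) $(Y\cap S)\setminus H=\{p\}$, and

(b) $\operatorname{Sep}(Y,S,H,Z)$ holds for all hypersurfaces $Z$ disjoint from $C\cup\{p\}$.

**3.2. Lemma.** *Let $Y_1,Y_2\in P(U)$ be different from $U$ and let $H,Z$ be hypersurfaces with $Z\neq Y_1$. Suppose $z\in\mathcal O(Y_1\setminus H)$ has zero set $(Z\cap Y_1)\setminus H$ and takes the value 1 at all points of $(Y_1\cap Y_2)\setminus H$. In characteristic 0 suppose also that the scheme $Y_1\cap Y_2$ is reduced off $H$. Then $\operatorname{Sep}(Y_1,Y_2,H,Z)$ holds.*

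*Proof.* As $H$ is a Cartier divisor, $U\setminus H$ is affine. We may assume $z=1$ on the scheme $(Y_1\cap Y_2)\setminus H$: in positive characteristic, replace $z$ by a Frobenius power. So some $w\in\mathcal O(U\setminus H)$ restricts to $z$ on $Y_1$ and to 1 on $Y_2$. Apply 2.1 to $w$ and the ideal of $(Y_1\cup Y_2)\setminus H$, and let $D$ be the closure of the resulting hypersurface. □

**3.3. Proposition.** *Let $Y$ be a curve not contained in the hypersurface $S$, and let $p\in Y\cap S$. In positive characteristic $\operatorname{Tr}(Y,S,p)$ always holds. In characteristic 0 it holds if and only if $T_pY\cap T_pS=0$.*

*Proof.* Suppose first that the characteristic is positive or $T_pY\cap T_pS=0$. In the second case the scheme $Y\cap S$ is reduced at $p$.

Let $\overline C\subseteq U^\circ\setminus\{p\}$ be a general linear curve section of $\overline U$ and put $C=\overline C\cap U$. The kernel of $\operatorname{Pic}(\overline C)\to\operatorname{Pic}(C)$ is finitely generated. By 2.5, the kernel $M$ of $\operatorname{Pic}(U)\to\operatorname{Pic}(C)$ therefore has finite rank. Hence there is a finite set $F\subseteq Y\setminus\{p\}$, containing the other points of $Y\cap S$, such that every element of $M$ becomes torsion on $Y\setminus F$.

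Choose a hypersurface $H\supseteq F$ missing $p$. If $Z$ is disjoint from $C\cup\{p\}$, then $\mathcal O(Z)\in M$. So a multiple of $Z$ is cut out on $Y\setminus H$ by a function $z$, which we scale to get $z(p)=1$. Now apply 3.2.

Conversely, assume that the characteristic is 0, that $H,C$ witness $\operatorname{Tr}(Y,S,p)$, and that $0\ne\xi\in T_pY\cap T_pS$. View $\xi$ as a $K[\varepsilon]$-point, $\varepsilon^2=0$, and let $V$ be a smooth projective compactification of $U$.

Consider the group of isomorphism classes of triples $(\mathcal L,s_1,s_2)$, where $\mathcal L$ is a line bundle on $V$ and $s_1,s_2$ trivialize it on $Y\setminus H$ and $S\setminus H$ respectively. Writing
$$s_1|_\xi\,/\,s_2|_\xi=c(1+\lambda\varepsilon),\qquad c\in K^*,$$
defines a homomorphism $\lambda$ from this group to $(K,+)$.

*Claim.* The image of $\lambda$ is finitely generated.

*Proof of the claim.* Send a triple to the class of $\mathcal L$ in $\operatorname{NS}(V)$ and the divisors of $s_1,s_2$ on the normalizations of the closures $\overline Y,\overline S\subseteq V$. These divisors have support in a fixed proper closed set. So this is a homomorphism to a finitely generated group, and it suffices to show that $\lambda$ vanishes on its kernel.

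For a triple in the kernel, $s_1$ and $s_2$ trivialize $\mathcal L$ on the normalizations. By 2.3 some power $\mathcal L^m$ is pulled back along a morphism that contracts the connected reduced scheme $\overline Y\cup\overline S$. So $\mathcal L^m$ has a trivialization $s$ on that scheme. Each $s_j^m/s$ is a unit on a projective variety and hence constant. Thus $m\lambda=0$. □

Since $K$ has infinite dimension over $\mathbb Q$, we can pick $\lambda_0$ outside the $\mathbb Q$-span of this image. Choose $w\in\mathcal O(U)$ with $w=1$ on $C\cup\{p\}$ and $dw(\xi)=\lambda_0$. Apply 2.1 with $J=I(C)\cap\mathfrak m_p^2$, and 2.2 with $T=Y\setminus(C\cup\{p\})$, over a field $k$ defining all the data. We get $z\in w+J$, defined over $k$, such that $Z=Z(z)$ is a hypersurface and $Z\cap Y$ is at most one $G$-orbit of smooth points of $Y$.

Let $D$ witness $\operatorname{Sep}(Y,S,H,Z)$. The sum of the conjugates of $D$ misses $S\setminus H$. On $Y\setminus H$ it cuts out a $G$-invariant effective divisor with the same support as $\operatorname{div}(z)$. So a multiple $D'$ of this sum cuts out $r\operatorname{div}(z)$ for some $r\geq1$. If $s$ is the canonical section of the closure of $D'$ in $V$, then $s_1=s/z^r$ and $s_2=s$ give $\lambda=-r\lambda_0$. This is a contradiction. □

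## 4. DEFINING THE FIBRES OF A FUNCTION

**4.1. Definition.** A triple $(S_1,S_2,H)$ of distinct hypersurfaces is **admissible** if every component of $S_1\cap S_2$ not contained in $H$ has a point $p$ for which there are curves $Y_1\subseteq S_1$ and $Y_2\subseteq S_2$ with $\operatorname{Tr}(Y_1,S_2,p)$ and $\operatorname{Tr}(Y_2,S_1,p)$.

Let $\Gamma$ be a nonempty finite union of hypersurfaces and let $Z$ be a hypersurface. Then $\operatorname{Const}(\Gamma,Z)$ says:

> $\operatorname{Sep}(S_1,S_2,H,Z)$ holds for all admissible $(S_1,S_2,H)$ with $S_1\neq Z$ and $S_1\cap S_2\subseteq\Gamma\cup H$.

This is a parameter free formula in $Z$ and the components of $\Gamma$.

By 3.3, the condition on $p$ holds whenever $S_1,S_2$ are smooth and transversal at $p$. In characteristic 0 the converse is true, because neither of $T_pS_1,T_pS_2$ can then contain the other. A generically reduced local complete intersection is reduced. So in characteristic 0, admissibility implies that $S_1\cap S_2$ is reduced off $H$. Now 3.2 gives:

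**4.2. Lemma.** *If $z\in\mathcal O(U)$ equals 1 on $\Gamma$ and $Z(z)$ is a hypersurface, then $\operatorname{Const}(\Gamma,Z(z))$ holds.* □

For the converse, let $Z_1,\dots,Z_N$ be distinct hypersurfaces, none contained in $\Gamma$, and put
$$E=\mathcal O\big(U\setminus(Z_1\cup\dots\cup Z_N)\big)^*/K^*.$$
Taking divisors on $\overline U$ shows that $E$ is free of rank at most $N+b$. Let $E_\Gamma$ be the subgroup of functions that are constant on each component of $\Gamma$. The quotient $E/E_\Gamma$ is torsion free. Put $N_0=2(b+1+\rho)$. This number depends on neither $\Gamma$ nor the $Z_i$.

**4.3. Theorem.** *Suppose $U$ is not exceptional. If $\operatorname{Const}(\Gamma,Z_i)$ holds for all $i$, then $\operatorname{rank}E_\Gamma\geq N-N_0$.*

*Proof.* Apply 2.1 with $w=0$ and $J=I(\Gamma)$. We get $\gamma\in\mathcal O(U)$ that vanishes to order one along each component of $\Gamma$ and has $Z(\gamma)=\Gamma\cup H$, where $H\not\subseteq\Gamma$ is a hypersurface different from the $Z_i$. For a component $\Delta$ of $\Gamma$, let $\Delta'$ be the dense open set of points of $\Delta\setminus(H\cup\bigcup Z_i)$ where $d\gamma\neq0$.

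(a) *A finite set $F$.* If $d\geq3$, put $F=\emptyset$.

Let $d=2$. For each component $\Delta$ and $p,q\in\Delta'$ consider the homomorphism
$$E\to K^*\otimes\mathbb Q,\qquad v\mapsto v(p)/v(q).$$
Since $E$ has finite rank, finitely many of these have the same common kernel as all of them. A function in that kernel maps each $\Delta'$ into a coset of the roots of unity. As $K$ is not algebraic over a finite field, such a coset is not cofinite in $K$, so the function is constant on $\Delta'$. Hence there is a finite $F\subseteq\bigcup\Delta'$ such that every $v\in E$ that is constant on $F$ lies in $E_\Gamma$.

(b) *The hypersurfaces $S_1,S_2$.* Let $\Lambda$ be the space of forms of degree $e$ vanishing on $F$, also viewed as functions on $U$. Take $e>|F|$ so large that $\gamma\in\Lambda$. Then $\Lambda$ defines an immersion off $F$, and at each point of $F$ its members have arbitrary differentials.

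For $g\in\Lambda$ let $\overline S_1,\overline S_2\subseteq\overline U$ be the zero sets of $g$ and $g+\gamma$. Put $S_j^\circ=\overline S_j\cap U^\circ$, $S_j=\overline S_j\cap U$ and
$$B=(S_1\cap S_2)\setminus H=(Z(g)\cap\Gamma)\setminus H .$$
Let $\mathcal T$ consist of $\overline H$, the $\overline Z_i$ and the components of $\overline U\setminus U$. If $d=2$, take $k$ and $G$ as in 2.2 for all these data. If $d\geq3$, put $k=K$ and $G=1$. We choose $g$ over $k$ such that, for $j=1,2$:

1. $\overline S_j$ is a hypersurface not in $\mathcal T$, the variety $S_j^\circ$ is smooth, and $\overline S_j\setminus S_j^\circ$ has codimension $\geq2$ in $\overline S_j$.
2. $dg$ and $d\gamma$ are independent at some point of each component of $B$.
3. For each $T\in\mathcal T$, the components of $S_j^\circ\cap T$ form at most one $G$-orbit.
4. Every $v\in E$ that is constant on $B\setminus\bigcup Z_i$ lies in $E_\Gamma$.

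Conditions 1 and 2 hold for general $g$ by Bertini. Since $F$ misses every $T\in\mathcal T$, condition 3 follows from Bertini if $d\geq3$ and from 2.2 if $d=2$. If $d=2$, condition 4 holds because $F\subseteq B$.

For condition 4 when $d\geq3$, let $\widetilde\Delta$ be the normalization of the closure of a component $\Delta$. Let $T_1,T_2,\dots$ be the finitely many hypersurfaces of $\widetilde\Delta$ outside $\Delta'$. For general $g$, its zero set on $\widetilde\Delta$ is irreducible, meets $\Delta'$, and meets each $T_l$ at a point that lies on none of the others. If $v\in E$ is nonconstant on $\Delta$, it has a zero along some $T_l$, so it is regular and zero at that point. Hence it is not a nonzero constant on $Z(g)\cap\Delta'$.

(c) *Counting ranks.* The triple $(S_1,S_2,H)$ is admissible and $B\subseteq\Gamma$. Let $D_i$ witness $\operatorname{Sep}(S_1,S_2,H,Z_i)$. Every conjugate of $D_i$ is again a witness. By condition 3, a multiple $D_i'\in\operatorname{Div}(U^\circ)$ of the sum of the closures of these conjugates satisfies, for some $r_i\geq1$,
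$$D_i'|_{S_1\setminus H}=r_iZ_i|_{S_1\setminus H},\qquad D_i'|_{S_2\setminus H}=0 .$$
Both $D_i'$ and $Z_i$ miss $B$, by the definition of Sep. For $\mathbf n\in\mathbb Z^N$ define divisors on $U^\circ$ by
$$A_1(\mathbf n)=\sum n_i(D_i'-r_i\overline Z_i),\qquad A_2(\mathbf n)=\sum n_iD_i' .$$
The restriction of $A_j(\mathbf n)$ to $S_j^\circ$ is $G$-invariant and supported on $\overline H\cup(\overline U\setminus U)$. By condition 3, such divisors form a group of rank at most $b+1$. So the equations
$$A_j(\mathbf n)|_{S_j^\circ}=0,\qquad\nu(A_j(\mathbf n))=0\qquad(j=1,2)$$
define a subgroup of $\mathbb Z^N$ of rank at least $N-N_0$.

Let $\mathbf n$ be in this subgroup. By condition 1, the intersection of $\overline S_j$ with $d-2$ general hyperplanes lies in $U^\circ$. So 2.5 gives $m\geq1$ and rational functions $u_j$ with $\operatorname{div}(u_j)=mA_j(\mathbf n)$. The restriction of $u_j$ to $S_j^\circ$ has divisor zero, and by condition 1 it is a nonzero constant.

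Both $u_j$ are units near $B$, and $B\subseteq S_1\cap S_2$. Therefore $v=u_2/u_1$ is constant on $B$. Its divisor is $m\sum n_ir_i\overline Z_i$, so $v\in E$, and $v\in E_\Gamma$ by condition 4. Independent vectors $\mathbf n$ give independent divisors, which proves the theorem. □

Call $f\in\mathcal O(U)$ **good** if $f^{-1}(c)$ is a hypersurface for almost all $c\in K$. Write $p\sim_fq$ for $f(p)=f(q)$.

**4.4. Corollary.** *If $U$ is not exceptional and $f$ is good, then $\sim_f$ is definable in $P(U)$.*

*Proof.* Choose $N>N_0+b$ distinct fibres $Z_i=f^{-1}(a_i)$ that are hypersurfaces. We claim that for every other hypersurface $\Gamma$,
$$f\text{ is constant on }\Gamma\iff\bigwedge_{i=1}^N\operatorname{Const}(\Gamma,Z_i).$$
If $f=c$ on $\Gamma$, apply 4.2 to $(f-a_i)/(c-a_i)$. Conversely, the $f-a_i$ generate a subgroup of $E$ of rank $N$. By 4.3 it meets $E_\Gamma$ nontrivially, since $N+(N-N_0)>N+b$. So a nonconstant rational function of $f$ is constant on $\Gamma$, and then so is $f$.

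Finally, $p\sim_fq$ holds just if $p,q$ lie on a hypersurface on which $f$ is constant, or together in one of the finitely many reducible fibres. □

## 5. THE FIELD AND ITS FINITE SUBSETS

**5.1. Proposition.** *Let $\mathcal U$ be the structure with universe $U$, a predicate for each closed subset of $U$, and the relations $\sim_f$ for good $f$. There is a good surjective $x:U\to K$ with the following property. If $U/{\sim_x}$ is identified with $K$ via $x$, then the field operations and all regular functions $U\to K$ are definable in $\mathcal U$.*

*Proof.* Suppose a finite dimensional space $\Lambda\ni1$ of regular functions defines a map with image of dimension $\geq2$. By Bertini, the zero set is a hypersurface for all members of a dense open subset of $\Lambda$. If $g$ is in this subset, then so is $g-c$ for almost all $c$. Hence a general $g\in\Lambda$ is good.

Apply this to the affine linear functions of a Noether normalization $U\to\mathbb A^d$. We obtain two coordinates $x,y$ of a finite surjection $U\to\mathbb A^d$ such that $x$, $y$ and $x+y$ are good.

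*Claim.* If $g$ is good and $x$ takes infinitely many values on $Z(g-x)$, then $g$ is definable.

Indeed, $x$ then takes almost all values $a$ there. For such $a$, we have $g(p)=a$ if and only if $p\sim_gq$ for some $q\in Z(g-x)$ with $x(q)=a$. The finitely many remaining fibres of $g$ are closed sets.

Since $(x,y):U\to K^2$ is onto, the claim applies to $y$ and $x+y$. This defines addition on $K$. The definable functions now form an additive group containing the constants.

Let $\Lambda$ be any finite dimensional space containing $1,x,y$. A general $g\in\Lambda$ is good and algebraically independent of $x$. Then $(x,g)$ is dominant, so the claim applies to $g-c$ for suitable $c$, and $g$ is definable. Every element of $\Lambda$ is a difference of two general ones. Hence all regular functions are definable, and the function $xy$ defines multiplication. □

**5.2. Reminder on coding** (cf. [Bauval1985], [BerGal2025]). In $W(K)$ the finite subsets of $K^n$ form a definable family. Each has the form $\{a\in A^n\mid\ell(a)\in A'\}$, where $A,A'\subseteq K$ are finite and the linear form $\ell$ is injective on $A^n$.

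The Zariski closed subsets of $K^n$ also form a definable family. A finite list of polynomials is computed by an arithmetic circuit, which we code by finite relations on $K$. The polynomials vanish at $a$ just if some finite function from the gates to $K$ respects the operations, has input $a$ and is zero at the output gates.

In particular, Zariski closures of members of a definable family are uniformly definable.

**5.3. Theorem.** *Let $X$ be a non-exceptional variety of dimension $\geq2$ over $K$.*

(i) *$P(X)$ is bi-interpretable with $W(K)$ after naming parameters. All constructible subsets of all powers of $X$ are definable in $P(X)$.*

(ii) *$P(X)$ interprets $(\mathbb N,+,\cdot)$ without parameters.*

*The same is true for $L(X)$.*

*Proof.* (i). Cover $X$ by finitely many affine charts. This interprets the set $X$ in the field $K$. By 5.2, the closed subsets of $X$ form a definable family in $W(K)$. So $W(K)$ interprets $L(X)$ and $P(X)$.

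For the other direction, fix a dense smooth affine open $U\subseteq X$. The poset $P(U)$ is definable in $P(X)$, using the components of $X\setminus U$ as parameters. By 4.4 and 5.1, $P(X)$ interprets the field $K$ and defines all regular functions on $U$.

Let $x,y$ be as in the proof of 5.1 and let $A\subseteq K$ be finite. Apply 2.1 to $w=\prod_{a\in A}(x-a)$ and $J=(y)$. We get a hypersurface $D$ with $x(D\cap Z(y))=A$. For arbitrary $D\in P(U)$, the set $A=x(D\cap Z(y))$ is finite or cofinite, and it is finite just if $A+A\neq K$. So $P(X)$ interprets $W(K)$.

The resulting isomorphism between $W(K)$ and its copy is induced by the regular function $x$, so it is definable in $W(K)$.

Elements of $P(X)$ are determined by their points. For the other composition it therefore suffices to define, in $P(X)$, the closed embedding $\iota:V\to K^n$ of each chart. On $V\cap U$ its coordinates are locally quotients of regular functions on $U$, so they are definable. If a hypersurface $T$ of $V$ meets $U$, then $\iota(T)$ is the Zariski closure of $\iota(T\cap U)$. By 5.2 it is definable uniformly in $T$. By 2.1, for $p\in V$ the point $\iota(p)$ is the only common point of the sets $\iota(T)$ with $p\in T$ and $T\cap U\neq\emptyset$. This proves both assertions.

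(ii). By (i) and 5.2 there is a parameter free formula $\theta(p,q,r;\bar c)$ whose instances include all finite ternary relations on points. Consider the sets
$$\{p\in C\cap Y\mid\theta(p,p,p;\bar c)\},$$
where $C$ is a curve and $Y\in P(X)$ does not contain $C$. They form a 0-definable family of finite sets, and by 2.1 all sizes occur.

Quantifying over instances of $\theta$, we can say of members $A_1,A_2,A_3$ that there is a bijection $A_1\to A_2$. We can likewise say that there are injections of $A_1$ and $A_2$ into $A_3$ with complementary images, or that there is a bijection $A_1\times A_2\to A_3$. These define equality, addition and multiplication of sizes.

The proof applies unchanged to $L(X)$, in which $P(X)$ is 0-definable. □

**5.4.** *Remark.* In particular $P(\mathbb C^2)$ interprets arithmetic and defines the set of affine subspaces, as asked in [Tressl2016, section 8]. For the latter, parameters are unavoidable because of the automorphism $(x,y)\mapsto(x,y+x^2)$.

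## 6. THE DECIDABLE CASE

**6.1. Proposition.** *If $X$ is an affine surface over $\overline{\mathbb F}_p$, then every expansion of $P(X)$ by finitely many constants is decidable.*

*Proof.* We use the following property, which goes back to Wiegand [Wiegan1986]:

$(*)$ If $Y\subsetneq X$ is closed and $F\subseteq Y$ is finite, then some curve $D$ has $D\cap Y=F$.

Indeed, an affine algebraic set of dimension $\leq1$ over $\overline{\mathbb F}_p$ has torsion Picard group. So $F$ is the zero set of a regular function on $Y$, and 2.1 applies.

Consider finitely many named points and distinct named curves. For each set $I$ of named curves, let $n_I$ be the number of unnamed points that lie on the curves in $I$ and on no other named curve. Then $n_I$ is infinite just if $|I|\leq1$. The *diagram* of the configuration consists of its equalities and incidences together with the numbers $n_I$ for $|I|\geq2$. The possible extensions by a new element are these:

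- A new point is taken from any $I$ with $n_I>0$.
- A new curve contains a subset of the named points and, for each $I\neq\emptyset$, a finite number $m_I\leq n_I$ of the points counted by $n_I$. By $(*)$, all such choices occur.

In both cases the new diagram is obtained from the old one and the choices by subtraction. By induction on formulas, we can therefore compute, for each formula and each pattern of equalities and incidences, an equivalent formula of Presburger arithmetic in the $n_I$. Presburger arithmetic is decidable. □

Since $P(X)$ is trivially decidable when $\dim X\leq1$, we obtain:

**6.2. Corollary.** *For an affine variety $X$ over $K$ the following are equivalent.*

(i) *$P(X)$ is undecidable.*

(ii) *$P(X)$ interprets $(\mathbb N,+,\cdot)$.*

(iii) *$P(X)$ is bi-interpretable with $W(K)$ after naming parameters.*

(iv) *$\dim X\geq3$, or $\dim X=2$ and $K$ is not algebraic over a finite field.* □

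## 7. HOMEOMORPHISMS

A homeomorphism induces an isomorphism of the posets, so it preserves the formulas Tr and Const. We need two further results.

- *Weak CIT* ([Zilber2002], see also [BoMaZa2007]). For a subvariety $W$ of a torus $\mathbb G_m^s$ in characteristic 0 there is a finite set of nontrivial characters with the following property. If $T$ is a coset of an algebraic subgroup and $S$ is a component of $W\cap T$ with $\dim S>\dim W-\operatorname{codim}T$, then one of these characters is constant on $S$.
- *Poizat's theorem* [Poizat2001, 4.15]. An infinite field interpretable in an algebraically closed field is definably isomorphic to it.

**7.1. Proposition.** *Let $\varphi:U\to U'$ be a homeomorphism of smooth affine varieties of dimension $d\geq2$ over $K$ and $K'$, with $U$ not exceptional. If $f\in\mathcal O(U)$ is good, then $\varphi$ maps $\sim_f$ to a constructible relation.*

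*Proof.* By 6.2, $U'$ is not exceptional. Let $N_0$ be the constant of 4.3 for $U'$. For $c$ in a cofinite set $K_0\subseteq K$, the sets $Z_c=\varphi(f^{-1}(c))$ are pairwise disjoint hypersurfaces.

Choose $N=N_0+2$ distinct elements $a_i\in K_0$, algebraic over the prime field, and remove them from $K_0$. Put $V=U'\setminus\bigcup Z_{a_i}$ and $E=\mathcal O(V)^*/K'^*$.

*Claim.* Some nonconstant $v\in E$ is constant on infinitely many $Z_c$.

*Proof of the claim.* Suppose $K$ has characteristic $p>0$. For nonempty finite $A\subseteq K_0\cap\overline{\mathbb F}_p$, a power of $f-a_i$ equals 1 on $f^{-1}(A)$. By 4.2 in $U$ and 4.3 in $U'$, the group $E_\Gamma$ is nonzero for $\Gamma=\bigcup_{c\in A}Z_c$. Choose $A$ for which its rank is least. Since the quotients $E/E_\Gamma$ are torsion free, enlarging $A$ does not change $E_\Gamma$. Any nontrivial $v\in E_\Gamma$ will do.

Suppose $K$ has characteristic 0. Then so has $K'$, because by 3.3 Tr fails for some isolated tangency in $U$. By 4.2 and 4.3, $E_{Z_c}$ has rank at least 2 for all $c\in K_0$.

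A basis of $E$ gives a morphism $\beta:V\to\mathbb G_m^s$. Let $W$ be the closure of its image. Each $\beta(Z_c)$ lies in a coset of codimension 2. Almost all $Z_c$ meet the open set where the fibres of $\beta$ have dimension $d-\dim W$, and for these $\dim\beta(Z_c)\geq\dim W-1$. By weak CIT, one nontrivial character $\chi$ is constant on $\beta(Z_c)$ for infinitely many $c$. Take $v=\chi\circ\beta$. □

Let $T$ be the normalization of $\mathbb A^1$ in the algebraic closure of $K'(v)$ in $K'(V)$. Then $v$ factors through a morphism $\tau:V\to T$, almost all of whose fibres are irreducible. So infinitely many $Z_c$ are full fibres of $\tau$.

Each $Z_{c'}$ with $c'\in K_0$ thus misses infinitely many fibres, and therefore $\tau$ is constant on it. It follows that almost all $Z_c$ are fibres of $\tau$. The image of $\sim_f$ is given by $\tau(p)=\tau(q)$, apart from finitely many closed classes. □

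The *perfection* of a variety of characteristic $p$ is obtained by adjoining all $p$-power roots to its structure sheaf. In characteristic 0 it is the variety itself. A field isomorphism $\sigma:K\to K'$ gives a conjugate variety $X^\sigma$ and a homeomorphism $\sigma:X\to X^\sigma$.

**7.2. Theorem.** *Let $\varphi:X\to X'$ be a homeomorphism of varieties over algebraically closed fields $K$ and $K'$. Suppose $\dim X\geq2$ and $X$ is not exceptional. Then $\varphi=\psi\circ\sigma$, where $\sigma:K\to K'$ is a field isomorphism and $\psi:X^\sigma\to X'$ lifts to a $K'$-isomorphism between the perfections of the normalizations.*

*In particular, if $X,X'$ are normal and $K$ has characteristic 0, then $\psi$ is an isomorphism of varieties.*

*Proof.* Choose a dense smooth affine open $U\subseteq X$ such that $U'=\varphi(U)$ lies in a smooth affine open subset of $X'$. The complement of $U$ has pure codimension 1, and so has that of $U'$. Hence $U'$ is affine.

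By 7.1, $\varphi$ takes all basic relations of the structure $\mathcal U$ of 5.1 to constructible relations. By 5.1 and Poizat's theorem, there is an isomorphism $\sigma:K\to K'$ such that $\sigma\circ g\circ\varphi^{-1}$ is constructible for every $g\in\mathcal O(U)$. Replacing $X$ by $X^\sigma$, we may assume that $K=K'$ and that $\varphi|_U$ is a constructible bijection.

Both projections from the top dimensional component of its graph are dominant and generically injective, hence purely inseparable. So $\varphi$ is an isomorphism of perfections over some dense open $U_0\subseteq U$. It identifies the perfect closures of $K(X)$ and $K(X')$ with a single field $\Omega$.

Let $\tilde x$ be a point of the normalization $\widetilde X$ over $x\in X$, and put $y=\varphi(x)$. Let $R,A\subseteq\Omega$ be the perfections of $\mathcal O_{\widetilde X,\tilde x}$ and $\mathcal O_{X',y}$ respectively.

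*Claim 1.* If $0\neq h\in A$, then $h\in R$ or $1/h\in R$.

*Proof.* We may assume that $h$ is a nonconstant element of $K(X)$. Consider the closure of its graph in $\widetilde X\times\mathbb P^1$. If the fibre over $\tilde x$ is finite, then Zariski's main theorem makes $h$ a morphism to $\mathbb P^1$ near $\tilde x$, and we are done.

Otherwise the closure contains $\{\tilde x\}\times\mathbb P^1$. For almost all $c$, every component of its fibre over $c$ meets the graph of $h|_{U_0}$. So $h=c$ along a hypersurface through $\tilde x$ that meets $U_0$. The corresponding hypersurface of $X'$ passes through $y$. Thus $h(y)=c$ for almost all $c$, which is absurd. □

*Claim 2.* $A\subseteq R$.

*Proof.* If $h\in A$ and $c\neq h(y)$, then by claim 1 one of $(h-c)^{\pm1}$ lies in $A\cap R$. So if claim 2 fails, there is $t\in A^*\cap R$ with $t(\tilde x)=0$.

Let $T$ be a component of $Z(t)$ through $\tilde x$. Since $\dim T\geq1$, some quotient $a_1/a_2$ of elements of $A$ has nonconstant restriction to $T$. Choose integers $m>0$ and $l$ with $m\operatorname{ord}_Ta_1=l\operatorname{ord}_Tt$. Both $a_j^mt^{-l}\in A$ have order 0 along $T$, and one of them is nonconstant on $T$. By the first sentence of the proof, some element of $A\cap R$ is then nonconstant on $T$.

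Taking a linear combination, we find $s\in A\cap R$ with $s(\tilde x)=0$ that is nonconstant on every such $T$. The zero sets of $s$ and $t$ pass through $\tilde x$ and have no common component there. So neither $s/t$ nor $t/s$ is in $R$. As $s/t\in A$, this contradicts claim 1. □

The inclusion $A\subseteq R$ is local, since both residue fields are $K$. As $R$ is integrally closed, it dominates the perfected local ring $R'$ of a point of $\widetilde{X'}$ over $y$. By symmetry, $R'$ dominates the perfected local ring of a point of $\widetilde X$ over $x$. That point must be $\tilde x$, so $R=R'$.

We obtain a bijection $\widetilde X\to\widetilde{X'}$ over $\varphi$ that preserves the perfected local rings inside $\Omega$. The sets
$$\{\tilde x\text{ over }O\mid h\text{ lies in the perfected local ring of }\tilde x\},\qquad O\subseteq X\text{ open},\ h\in\Omega,$$
generate the topology of $\widetilde X$. The structure sheaf of the perfection is given by intersections of these rings. Hence the bijection is an isomorphism of perfections. □

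## 8. EARLIER WORK

Undecidability of the lattice of Zariski closed sets goes back to Grzegorczyk [Grzego1951]. The interpretation of arithmetic in [Tressl2016, 7.1] compares finite sets by means of closed sets with many components. Such sets are not available in $P(X)$.

Berarducci and Gallinaro [BerGal2025] start from a characterization of lines and conics in $\mathbb P^2$ in characteristic 0. They also axiomatize $W(\mathbb C)$ relative to arithmetic, a topic we do not touch. The coding of finite relations in 5.2 appears in their paper, where the idea is credited to Mamino.

The formula Sep is a variant of the *linking* of divisors used by Kollár and in [KLOS2023] to recover linear equivalence on projective varieties. Hilbertian fields also play a role there. What we add is the universal quantification over the linked pair in 4.1, together with the uniform bound 4.3. This recognizes fibres by a first order formula and needs neither properness nor uncountability.

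Castle and O'Gorman [CasOGo2026] use uncountability to show that images of hyperplane sections form a constructible family, and then apply Zilber's trichotomy. Here 7.1 and 5.1 replace these two steps. The rest of the proof of 7.2, via Poizat's theorem and Zariski's main theorem, follows the same plan as theirs. They also treat reducible varieties.

Two cases are left open by our results.

(1) For which non-affine surfaces $X$ over $\overline{\mathbb F}_p$ is $P(X)$ decidable?

(2) Do 5.3 and 7.2 extend to schemes of finite type over fields that are not algebraically closed, for instance to surfaces over $\mathbb Q$?
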